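\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gen}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{remar}[theor]{Remark}
\newtheorem{examp}[theor]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The range of ordered $K$-theory in real rank zero}
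\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countable monoid is the Murray--von Neumann monoid of a $C^*$-algebra with real rank zero and finite nuclear dimension if and only if it is an almost unperforated conical refinement monoid with a halving property, which we show to hold in every $C^*$-algebra with real rank zero. This solves the realization problem for all countable almost unperforated monoids, with no assumption of cancellation or divisibility and no restriction on the ideals. We also determine which of these monoids can order a given filtered $K$-theory with torsion-free $K_1$-groups. As an application, every separable stable $C^*$-algebra with real rank zero and almost unperforated monoid, whose quotients have torsion-free $K_1$, contains a UCT subalgebra of nuclear dimension at most one with the same ideal lattice and the same ordered $K$-theory on all subquotients.
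\end{abstract}

\maketitle

\section{Introduction}

The Murray--von Neumann classes of projections in matrices over a $C^*$-algebra $\fA$ form a monoid $V(\fA)$. When $\fA$ has real rank zero, this is a conical refinement monoid which records the ideal lattice of $\fA$ and the ordered $K_0$-groups of all subquotients. The \emph{realization problem} asks which monoids occur; see \cite{ABCPV} for its history. For AF algebras it was solved by Elliott \cite{El1} and by Effros, Handelman and Shen \cite{EHS}, and Elliott later included $K_1$ and torsion (\cite{El2}, \cite{El3}). On the purely infinite side there are range theorems of R{\o}rdam \cite{Ro1}, of Goodearl, Pardo and Wehrung \cite{GPW}, and of Arklint, Bentmann and Katsura \cite{ABK}. Recently Ara, Bosa, Cantier, Pardo and Vilalta \cite{ABCPV} realized the countable primely generated conical refinement monoids in which $2x\le x$ for all $x$. They asked whether their results for regular rings, which cover all finitely generated conical refinement monoids (see also \cite{ABP}), have a $C^*$-algebraic counterpart.

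Much less is known when finite and infinite subquotients are mixed. Eilers, Restorff and Ruiz \cite{ERR} showed, under mild hypotheses, that the order on the $K_0$-group of a full extension is dictated by the ideal and the quotient. They also exhibited many other orders on extensions which are not full. The range was found for graph $C^*$-algebras with one ideal in \cite{EKTW}, but there every mixed extension is full.

We determine the range of $V$ on the $C^*$-algebras with real rank zero and finite nuclear dimension. The answer involves one new axiom, the \emph{halving property}
\[
a+x=b+x\quad\Longrightarrow\quad a+z=b+z\ \text{ for some $z$ with $2z\le x$}.
\]
It holds in $V(\fA)$ whenever $\fA$ has real rank zero (Theorem~\ref{t:halving}). Our first main result, Theorem~\ref{t:range}, says that the countable monoids in the range are exactly the almost unperforated conical refinement monoids with this property, and that each of them comes from a UCT algebra of nuclear dimension at most one. For separative monoids, halving expresses that an index map out of a commutative AF subquotient must vanish. Our second main result, Theorem~\ref{t:kone}, adds the $K_1$-groups and index maps. If these $K_1$-groups are torsion-free, then the filtered $K$-theory of a separable purely infinite algebra with real rank zero can be ordered by any such monoid with the same ideals and $K_0$-groups, provided only that $K_1$ vanishes on the subquotients which the order forces to be stably commutative.

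There are three applications. \textbf{First}, the realization problem is solved for all countable tame monoids, in particular for the finitely generated ones. \textbf{Second}, real rank zero and finite nuclear dimension imply almost unperforation and stable weak cancellation. The latter is a standing hypothesis in \cite{ERR}, and is now known not to follow from real rank zero alone (\cite{X1}, \cite{X2}). \textbf{Third}, we obtain nuclear subalgebras carrying the whole ordered $K$-theory of a given algebra, in the spirit of the AF-embeddings of Perera and R{\o}rdam \cite{PR}. We do not settle the realization problem for monoids which are not almost unperforated, and our algebras never have torsion in $K_1$.

The main step takes place in an ultrapower of the monoid. There, any finite system of relations can be balanced up to infinitesimals, and can then be implemented by one automorphism of a dimension group. Crossed products of AF algebras have been used in range problems since \cite{Ro1}. We use a new crossed product at each stage of an inductive limit.

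\section{Preliminaries}

All monoids are commutative. We write $x\le y$ if $y=x+z$ for some $z$, and $x\propto y$ if $x\le ny$ for some $n$. An \emph{ideal} of a monoid $M$ is a submonoid $I$ such that $x\le y\in I$ implies $x\in I$. The ideal generated by $x$ is $\gen{x}=\{y: y\propto x\}$. The quotient $M/I$ identifies $x$ and $y$ when $x+I$ meets $y+I$. The Grothendieck group of $M$ is denoted by $K_0(M)$.

We call $M$ \emph{conical} if $x+y=0$ implies $x=0$, and a \emph{refinement monoid} if any two decompositions of an element as a finite sum have a common refinement. The ideals of a conical refinement monoid form a distributive lattice, and its ideals and quotients are conical refinement monoids. We call $M$ \emph{almost unperforated} if $(k+1)x\le ky$ implies $x\le y$, and \emph{separative} if $a+x=b+x$ with $x\propto a$ and $x\propto b$ implies $a=b$. See \cite{AGOP}.

\begin{defin}
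A monoid has the \emph{halving property} if whenever $a+x=b+x$, there is $z$ with $2z\le x$ and $a+z=b+z$. An element $x$ is \emph{abelian} if $2z\le x$ implies $z=0$. A subquotient $J/I$ is \emph{of abelian type} if it equals $\gen{x}$ for an abelian $x\in J/I$.
\end{defin}

\begin{remar}\label{r:facts}
Let $\fA$ have real rank zero. The following facts will be used freely.
\begin{enumerate}
\item Hereditary subalgebras, quotients and $\fA\otimes\K$ have real rank zero, and have approximate identities of projections \cite{BP}. The monoid $V(\fA)$ is a conical refinement monoid, its ideals and quotients correspond to those of $\fA$, and $K_0(\fA)=K_0(V(\fA))$ \cite{AGOP}. Since projections lift, $K_1(\fI)$ is a subgroup of $K_1(\fA)$ for every ideal $\fI$.
\item $\fA$ has stable weak cancellation if and only if $V(\fA)$ is separative \cite[Proposition~2.1]{AMP}. In that case, for a projection $p$, the group $U(p\fA p)/U_0(p\fA p)$ is canonically isomorphic to $K_1$ of the ideal generated by $p$ \cite{AGOR}.
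\item If $\fA$ is unital, the unitaries with finite spectrum are dense in $U_0(\fA)$ \cite{Lin1}.
\end{enumerate}
\end{remar}

The next lemma is of a standard kind; part (a) goes back to Wehrung \cite{We}. Let $I_x$ be the ideal generated by $\{z:2z\le x\}$.

\begin{lemma}\label{l:split}
Let $M$ be a conical refinement monoid.
\begin{itemize}
\item[(a)] If $m,n\ge1$ and $(m+n-1)z\le x+y$, then $z=z_1+z_2$ with $mz_1\le x$ and $nz_2\le y$.
\item[(b)] If $x=2z+w$ and $2z'\le x$, there is $z''$ with $2z''\le w$ and $z'\propto z+z''$.
\item[(c)] $I_x$ is the directed union of the ideals $\gen z$ with $2z\le x$, and $x$ is abelian modulo any ideal containing $I_x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $k=m+n-1$. Refinement gives decompositions $z=z_i'+z_i''$ for $1\le i\le k$ with $\sum z_i'\le x$ and $\sum z_i''\le y$. Take a common refinement $z=\sum_S z_S$, indexed by the subsets of $\{1,\dots,k\}$, with $z_i'=\sum_{S\ni i}z_S$ and $z_i''=\sum_{S\not\ni i}z_S$. Let $z_1$ be the sum of the $z_S$ with $|S|\ge m$, and $z_2$ the sum of the others.

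For (b), apply (a) to $2z'\le w+2z$ with $m=2$ and $n=1$. The first claim of (c) follows from (b), and the second from (a) with the same $m$ and $n$.
\end{proof}

\section{Necessary conditions}

The last step of the following proof is the familiar formula for the characteristic function of a unitary colligation.

\begin{theor}\label{t:halving}
If $\fA$ has real rank zero, then $V(\fA)$ has the halving property.
\end{theor}

\begin{proof}
We may assume that $\fA$ is stable. Let $e,f$ be projections orthogonal to a projection $p$, and let $v^*v=p+e$ and $vv^*=p+f$. Put $t=pvp$. Approximating $\operatorname{Re}t$ by an element with finite spectrum, we write $p=p_++p_-$ with $\pm p_\pm(\operatorname{Re}t)p_\pm\ge-\frac14p_\pm$. Put $s=p_+-p_-$, $k=\operatorname{Re}(st)$ and $c=p_-kp_+$. Choose a projection $g\in\overline{c^*\fA c}$ with $\|c-cg\|<\frac14$. Then $g\le p_+$, and $g$ is equivalent to a projection in $\overline{c\fA c^*}\subseteq p_-\fA p_-$. Hence $2[g]\le[p]$.

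Let $q=p-g$, so that $qkq\ge-\frac12q$. The partial isometry $w=-(s+f)v$ has source $q+e'$ and range $q+f'$, where $e'=g+e$ and $f'=g+f$. Since $\operatorname{Re}(q-qwq)=q+qkq$, the element $q-qwq$ is invertible in $q\fA q$. Put
\[
y=(q-qwq)^{-1}qwe',\qquad w'=f'we'+f'wq(q-qwq)^{-1}qwe'.
\]
Then $w(y+e')=y+w'$, so $y^*y+e'=y^*y+w'^*w'$ and $w'^*w'=e'$. The same construction applied to $w^*$ produces $w'^*$, so $w'w'^*=f'$. Thus $[g]+[e]=[g]+[f]$.
\end{proof}

\begin{propo}\label{p:index}
A separative conical refinement monoid has the halving property if and only if $K_0(I)\to K_0(J)$ is injective whenever $J/I$ is of abelian type.
\end{propo}

\begin{proof}
Assume halving, and let $J/I=\gen y$ with $y$ abelian. Suppose $a+x=b+x$ with $a,b\in I$ and $x\in J$, say $x\le ny$ modulo $I$. Repeated halving gives $z$ with $a+z=b+z$ and $(n+1)z\le x$. By Lemma~\ref{l:split}(a), the image of $z$ in $J/I$ is a sum of elements $z'$ with $2z'\le y$. Hence $z\in I$.

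Conversely, assume injectivity and let $a+x=b+x$. Taking $I=I_x+\gen{a+b}$ and $J=\gen{x+a+b}$, we get $w\in I$ with $a+w=b+w$. Modulo $I_x+\gen b$ we have $x=x+2a$ with $x$ abelian, so $a\in I_x+\gen b$. Likewise $b\in I_x+\gen a$. By Lemma~\ref{l:split}(c) there is $z$ with $2z\le x$, $w\propto a+z$ and $w\propto b+z$. Separativity gives $a+z=b+z$.
\end{proof}

\begin{defin}
A conical refinement monoid is \emph{admissible} if it has the halving property and
\begin{equation}\label{e:U}
\text{for every $C$ there is $n$ such that $nx\le Cy$ implies $x\le y$.}
\end{equation}
\end{defin}

Almost unperforation implies \eqref{e:U}. We will see in Corollary~\ref{c:au} that admissible monoids are almost unperforated. Results of this type for simple refinement monoids are in \cite{OPR}.

\begin{lemma}\label{l:dimnuc}
If $\fA$ has real rank zero and finite nuclear dimension, then $V(\fA)$ is admissible.
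\end{lemma}

\begin{proof}
Let $m$ be the nuclear dimension. By Robert's comparison theorem \cite{Rob}, $(k+1)x\le ky$ implies $x\le(m+1)y$. Put $N=2m+2$ and suppose $4Nx\le2y$. By Lemma~\ref{l:split}(a), $x=x_1+x_2$ with $2Nx_i\le y$. Write $y=2Nx_1+y'$. The same lemma gives $x_2=x'+x''$ with $Nx'\le y'$ and $Nx''\le2Nx_1$. Then $3Nx''\le2N(3x_1)$, so $x''\le3(m+1)x_1$, and $x\le(3m+4)x_1+x'\le y$. By iteration, $(4N)^jx\le2^jy$ implies $x\le y$. This proves \eqref{e:U}, and halving is Theorem~\ref{t:halving}.
\end{proof}

\begin{lemma}\label{l:sep}
Admissible monoids are separative.
\end{lemma}

\begin{proof}
If $a+2x=b+2x$, then repeated halving and \eqref{e:U} give $z\le x$ with $a+z=b+z$, so $a+x=b+x$. Hence $x$ can be cancelled from $a+x=b+x$ when $x\le a$ and $x\le b$. If only $x\propto a$ and $x\propto b$, then $x$ is a sum of elements below both $a$ and $b$, and we cancel these one at a time.
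\end{proof}

\section{From relations to dimension groups}

In this section $M$ is admissible, and $M^*$ is its ultrapower along a free ultrafilter on the natural numbers. By \L o\'s's theorem, $M$ and $M^*$ satisfy the same first-order statements with parameters in $M$. In particular $M^*$ is admissible. We also use \emph{saturation}: countably many first-order conditions in an ultrapower have a common solution if any finitely many of them do.

\subsection{Balancing relations up to infinitesimals}

Write $z\ll x$ if $nz\le x$ for all $n$, and put $J_x=\{z\in M^*:z\ll x\}$.

\begin{lemma}\label{l:inf}
The following hold in $M^*$.
\begin{itemize}
\item[(a)] $J_x$ is an ideal, and $J_x\subseteq J_y$ if $x\propto y$.
\item[(b)] If $z\ll x_1+\dots+x_k$, then $z=\sum z_i$ with $z_i\ll x_i$.
\item[(c)] If $z\ll x$, then $x=z+x'$ with $x\propto x'$.
\item[(d)] $\gen x/J_x$ is the positive cone of a dimension group.
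\end{itemize}
\end{lemma}

\begin{proof}
The inclusion in (a) follows from \eqref{e:U}, and it gives $J_x+J_x\subseteq J_{2x}\subseteq J_x$. Part (b) follows from Lemma~\ref{l:split}(a) and saturation. For (c), write $x=2z+w$ and put $x'=z+w$.

For (d), suppose $a+c=b+c$ with $c\propto x$. By halving and saturation, $a+z=b+z$ for some $z\in J_x$. It follows that the conical refinement monoid $\gen x/J_x$ is cancellative. So it is the positive cone of a directed group with Riesz interpolation, and it remains to prove unperforation.

Let $g=[a]-[b]$ satisfy $kg\ge0$ with $k\geq 1$. Then $c=k[b]$ satisfies $c+jg\ge0$ for all $j\ge0$. Fix $n$. By interpolation there is $z_1\ge0,-g$ with $z_1\le c+jg$ for $0\le j\le n-1$. Repeating this with $c-z_1$ and $n-1$, and so on, gives $z_1,\dots,z_n\ge0,-g$ with sum at most $c$. One more interpolation gives $[z]\ge0,-g$ with $n[z]\le c$. In $M^*$ this reads $b\le a+z+w$ and $nz\le kb+w'$ with $w,w'\in J_x$. So $z'=z+w$ satisfies $b\le a+z'$ and $nz'\le kb+x$. By saturation one $z'$ works for all $n$. It lies in $J_x$ by (a), so $g\ge0$.
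\end{proof}

A \emph{chart} is a finitely generated free monoid $F$ with a homomorphism $\phi:F\to M^*$ which is nonzero on the generators. We call $\phi(w)$ the \emph{value} of $w$. A generator which would receive the value $0$ in some construction is tacitly omitted. A \emph{morphism} of charts is a homomorphism preserving values. It is a \emph{subdivision} if it sends each generator to a sum of distinct generators, and these sums have disjoint supports.

\begin{propo}\label{p:normal}
Let $F$ be a chart, and let $r,s\in F$ have the same value. Then there is a morphism $\theta$ such that
\begin{equation}\label{e:normal}
\theta(r)=d+\bar r,\qquad\theta(s)=d+\bar s,\qquad\phi(\bar r+\bar s)\ll\phi(d).
\end{equation}
\end{propo}

Further morphisms preserve \eqref{e:normal}, so finitely many pairs can be treated at once.

\begin{proof}
Let $c$ be the coordinatewise minimum of $r$ and $s$. We first arrange that $\phi(r)\propto\phi(c)$. By refinement, $\phi(r)$ is a sum of elements $w$, each satisfying $w\le\phi(y)$ and $w\le\phi(y')$ for some generators $y$ in $r$ and $y'$ in $s$. We treat these in turn. At each stage an original generator $y$ has become the sum of a generator $\hat y$ and of generators occurring in the current $c$. The ideal $\gen{\phi(c)}$ never decreases. If $y=y'$, then $w\propto\phi(c)$. Otherwise, refining twice gives $w=w_0+w_1$ with $w_1\propto\phi(c)$, $w_0\le\phi(\hat y)$ and $w_0\le\phi(\hat y')$. We then split one and the same new generator, of value $w_0$, off both $\hat y$ and $\hat y'$. Afterwards $w\propto\phi(c)$.

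Now put $x=\phi(c)$, $r=c+r_0$ and $s=c+s_0$, and let $y$ range over the generators in $r+s$. We use the Shen condition \cite{EHS}: a positive homomorphism from $\Z^n$ to a dimension group factors through a positive homomorphism $\Z^n\to\Z^{n'}$ with the same kernel. By Lemma~\ref{l:inf}(d) it gives $m_k\in\gen x$, integers $t_{yk}\ge0$ and $w_y,w_y'\in J_x$ with
\[
\phi(y)+w_y=\sum_kt_{yk}m_k+w_y',
\]
such that the matrix $(t_{yk})$ sends $r_0$ and $s_0$ to the same vector. Refining these equations splits each occurrence of $m_k$ into a part of $\phi(y)$ and a part of $w_y$. In a common refinement of these splittings of $m_k$, let $m_k'$ be the piece which belongs to the first part every time. All other pieces lie in $J_x$. Hence $\phi(y)=\sum_kt_{yk}m_k'+w_y''$ with $w_y''\in J_x$. These formulas define a morphism $\theta$ to a chart with generators of values $m_k'$ and $w_y''$, the generators outside $r+s$ being kept. Let $d$ be $\theta(c)$ plus the part of $\theta(r_0)$ supported on the generators of the first kind.
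\end{proof}

\begin{corol}\label{c:au}
Admissible monoids are almost unperforated.
\end{corol}

\begin{proof}
Let $(k+1)x+w=ky$ in $M$. Apply Proposition~\ref{p:normal} to this relation in a chart with generators of values $x,y,w$. Write the images of the first two generators as $x_0+x_1$ and $y_0+y_1$, where $x_1,y_1$ collect the generators with values in $J_y$. By \eqref{e:normal}, $(k+1)x_0\le ky_0$ in the chart. So $y_0=x_0+t$ with $y_0\le(k+1)t$. Then $y\propto\phi(t+y_1)$, so $\phi(x_1)\le\phi(t+y_1)$. Hence $x\le y$ in $M^*$, and therefore in $M$.
\end{proof}

\subsection{Keeping track of $K_1$}

\begin{defin}
Let $\fB$ be a separable stable $C^*$-algebra with real rank zero and stable weak cancellation. For a homomorphism $\omega:M\to V(\fB)$ and an ideal $I$ of $M$, let $\fB(I)$ be the ideal generated by $\omega(I)$. We call $\omega$ an \emph{ordering} of $\fB$ if $I\mapsto\fB(I)$ is an isomorphism of ideal lattices and $\omega$ induces isomorphisms $K_0(I)\to K_0(\fB(I))$. An ordering is \emph{unobstructed} if $K_1(\fB(J)/\fB(I))=0$ whenever $J/I$ is of abelian type.
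\end{defin}

From now until Theorem~\ref{t:range}, \emph{either $\omega$ is an unobstructed ordering of $\fB$, or $\fB=0$ and $\omega=0$}. The second case suffices for Theorem~\ref{t:range}.

Let $\cP$ be the following groupoid. An object is a pair $(m,p)$, where $m\in M$ and $p$ is a projection in a matrix algebra over $\fB$ with $[p]=\omega(m)$. The isomorphisms $(m,p)\to(m,q)$ are the homotopy classes of partial isometries with source $p$ and range $q$, and there are no others. Under direct sum, $\cP$ is symmetric monoidal and its monoid of isomorphism classes is $M$. We use one symbol for an object and its class. The flip of $x\oplus x$ is homotopic to the identity. Hence the sum of a finite family of objects with multiplicities is defined up to a canonical isomorphism, which we suppress. By Remark~\ref{r:facts}, the automorphism group of $x$ is the subgroup $K_1(\fB(\gen x))$ of $K_1(\fB)$.

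A \emph{summand} $z$ of $x$ is given by an isomorphism $x\cong x'\oplus z$. An isomorphism $x\oplus a\to x\oplus b$ is \emph{supported on $z$} if it has the form $\id_{x'}\oplus f$.

\begin{lemma}\label{l:P}
The groupoid $\cP$ has the following properties.
\begin{itemize}
\item[(P1)] Every isomorphism $x_1\oplus x_2\to y_1\oplus y_2$ is the rearrangement given by some decompositions $x_i\cong z_{i1}\oplus z_{i2}$ and $y_j\cong z_{1j}\oplus z_{2j}$.
\item[(P2)] Every isomorphism $x\oplus a\to x\oplus b$ is supported on a summand $z$ of $x$ with $2z\le x$.
\item[(P3)] If $z$ and $z'$ are summands of $x$ with $z\propto z'$, then every automorphism of $x$ supported on $z$ is supported on $z'$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\fB=0$, this is just refinement and halving. Otherwise, (P3) follows from the description of the automorphism groups.

For (P2), let $f$ be the isomorphism. Halving gives $x\cong z\oplus z\oplus w$ and an isomorphism $f_0:x\oplus a\to x\oplus b$ supported on the first copy of $z$. The quotient of $\gen{x+a}$ by $I=I_x+\gen a$ is of abelian type, so $f_0^{-1}f\in K_1(\fB(I))$. By Lemma~\ref{l:split} and continuity of $K_1$, we have $f_0^{-1}f\in K_1(\fB(\gen{z+z''+a}))$ for a summand $z''$ of $w$ with $2z''\le w$. Then $f$ is supported on $z\oplus z''$.

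For (P1), let $f$ be the isomorphism. Refinement in $M$ gives some rearrangement $f_0$ with the same source and range. Put $I_i=\gen{x_i}$, $I=I_1\cap I_2$ and $\kappa=f_0^{-1}f\in K_1(\fB(I_1+I_2))$. Modulo $\fB(I)$, the class $\kappa$ has components $\kappa_i\in K_1(\fB(I_i)/\fB(I))$. Their indices are $\delta$ and $-\delta$ for some $\delta=[b]-[a]\in K_0(I)$. As $\delta$ vanishes in $K_0(I_i)$, separativity gives $x_i+a=x_i+b$ for $i=1,2$. Refine the first equation and remove the resulting common part of $a$ and $b$. This does not change $\delta$, so we can do the same with the second. We obtain
\[
x_1=x_1'+a=x_1'+b,\qquad x_2=x_2'+b=x_2'+a.
\]
Choose decompositions $x_1\cong x_1'\oplus a$ and $x_2\cong x_2'\oplus b$ which have a common refinement with those defining $f_0$. Choose isomorphisms $v_1:x_1\to x_1'\oplus b$ and $v_2:x_2\to x_2'\oplus a$, and view their ranges as summands of $x_1\oplus x_2$. Modulo $\fB(I)$, the $v_i$ are unitaries with indices $\delta$ and $-\delta$. Composing with automorphisms of the $x_i$, we may therefore assume that their classes are the $\kappa_i$. Then $\kappa$ and $v_1\oplus v_2$ differ by an element of $K_1(\fB(I))$, which we absorb into $v_1$. Now $f=f_0(v_1\oplus v_2)$ rearranges the preimages under $v_1$ and $v_2$ of the pieces of the common refinement.
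\end{proof}

These properties pass to the ultrapower $\cP^*$, whose monoid of isomorphism classes is $M^*$. By induction, (P1) extends to any number of summands. So finitely many decompositions of an object have a common refinement.

From now on, a chart includes a choice of an object of $\cP^*$ in the class $\phi(y)$ for each generator $y$. This makes $\phi(w)$ an object for every $w\in F$. A morphism $\theta$ includes isomorphisms $\phi(y)\to\phi(\theta(y))$, whose direct sums are again denoted by $\theta$. Equality of morphisms includes equality of these isomorphisms. A morphism in the earlier sense becomes one in the new sense by arbitrary choices.

\begin{lemma}\label{l:sub}
Let $w\in F$, and let $f:\phi(w)\to x_1\oplus\dots\oplus x_n$ be an isomorphism. Then there are a subdivision $\theta$, a decomposition $\theta(w)=\sum w_l$ and isomorphisms $f_l:\phi(w_l)\to x_l$ with $f=(\bigoplus f_l)\theta$.
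\end{lemma}

\begin{proof}
By (P1), each occurrence of a generator $y$ in $w$ yields a decomposition of $\phi(y)$ into $n$ parts. Subdivide $y$ according to a common refinement of these decompositions.
\end{proof}

\subsection{The automorphism}

Fix $L\ge2$. A chart is \emph{graded} if each generator has a degree in $\Z/L$. Subdivisions of graded charts are taken to preserve degrees. A morphism $\sigma:F\to F'$ is \emph{good} if for each generator $x$ we have $\sigma(x)=\hat x+p_x$, where $\phi(p_x)\ll\phi(\hat x)$, and $\hat x$ is a sum of distinct generators which occur in no $p_{x'}$ and in no $\hat x'$ with $x'\ne x$. The generators in the elements $\hat x$ are called \emph{private}.

\begin{lemma}\label{l:amalg}
Let $\sigma,\tau:F\to F'$ be morphisms of graded charts, of degrees $0$ and $1$, with $\sigma$ good. Then there are morphisms $\sigma',\tau':F'\to F''$ of graded charts, of degrees $0$ and $1$, with $\sigma'$ good and $\tau'\sigma=\sigma'\tau$.
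\end{lemma}

\begin{proof}
Let $y$ be a generator of $F'$ which is not private. If $y$ occurs in $p_x$, then $\phi(y)\ll\phi(\tau(x))$. By Lemma~\ref{l:inf}(b) and a common refinement, we can decompose $\phi(y)$ so that for every such $x$, each piece is $\ll\phi(z)$ for some generator $z$ in $\tau(x)$. Introduce a generator of $F''$ of degree $\deg y+1$ for each piece, and let $\tau'(y)$ be their sum.

Let $N$ bound the coefficients of all the $p_x$. For a generator $z$ of $F'$, let $q_z$ be $N$ times the sum of those generators just introduced which have degree $\deg z$ and value $\ll\phi(z)$. By Lemma~\ref{l:inf}(a) and (c), we can put $\sigma'(z)=\hat z+q_z$ with a new generator $\hat z$ such that $\phi(z)\propto\phi(\hat z)$. Then $\sigma'$ is good.

By construction, $\sigma'\tau(x)=w_x+\tau'(p_x)$, where $w_x$ has degree $\deg x+1$ and contains $\hat z$ for every $z$ in $\tau(x)$. So $\phi(x)\propto\phi(w_x)$, and separativity gives an isomorphism $f:\phi(\hat x)\to\phi(w_x)$. By (P3) we may choose $f$ so that $f\oplus\tau'$ equals
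\[
\sigma'\tau\sigma^{-1}:\phi(\hat x)\oplus\phi(p_x)\to\phi(w_x)\oplus\phi(\tau'(p_x)).
\]
Apply Lemma~\ref{l:sub} to $f^{-1}$ and to the decomposition of $\phi(\hat x)$ given by the private generators. After a subdivision of $F''$, this defines $\tau'$ on these generators so that $\tau'\sigma$ and $\sigma'\tau$ agree on $x$. We do this for each $x$ in turn. Subdivisions keep $\sigma'$ good.
\end{proof}

\begin{propo}\label{p:auto}
Let $F$ be a chart, and let $f_i:\phi(r_i)\to\phi(s_i)$ be finitely many isomorphisms, with $r_i,s_i\in F$. Then there are
\begin{itemize}
\item an ordered direct sum $G=\bigoplus_{j\in\Z/L}G_j$ of countable dimension groups, with an order automorphism $\alpha$ such that $\alpha(G_j)=G_{j+1}$,
\item objects $\phi(g)$ and isomorphisms $\alpha:\phi(g)\to\phi(\alpha(g))$, both additive in $g\in G_+$, with $\phi(g)\neq0$ for $g\neq0$,
\item a morphism $\theta:F\to G_+$ and elements $c_i,g_i,c_i',g_i'\in G_+$,
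\end{itemize}
such that
\begin{equation}\label{e:two}
\theta(r_i)=c_i+\alpha(g_i),\qquad c_i+g_i=c_i'+g_i',\qquad\theta(s_i)=c_i'+\alpha(g_i'),
\end{equation}
and $\theta f_i\theta^{-1}=(\id_{\phi(c_i')}\oplus\alpha)(\id_{\phi(c_i)}\oplus\alpha)^{-1}$.
\end{propo}

\begin{proof}
We suppress the morphisms by which the chart is changed. By Proposition~\ref{p:normal}, assume $r_i=d_i+\bar r_i$ and $s_i=d_i+\bar s_i$ with $\phi(\bar r_i+\bar s_i)\ll\phi(d_i)$. By repeated use of (P2) and saturation, $f_i$ is supported on a summand $z_i^0\ll\phi(d_i)$ of $\phi(d_i)$. By saturation there is $z_i\in M^*$ with
\[
z_i^0+\phi(\bar r_i+\bar s_i)\ll z_i\ll\phi(d_i).
\]
In particular $z_i+\phi(\bar r_i)=z_i+\phi(\bar s_i)$.

Write $3z_i=\sum_yz_{iy}$, where $y$ ranges over the generators in $d_i$ and $z_{iy}\ll\phi(y)$. Subdivide each generator $y$ as follows: for each relevant $i$, take $L$ generators of value $z_{iy}$, one of each degree, and give the remainder degree $0$. The chart is now graded. Moreover $d_i\ge\sum_jb_{ij}$, where $b_{ij}$ is a sum of distinct generators of degree $j$, has value $3z_i$, and the $b_{ij}$ have pairwise disjoint supports.

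Let $\bar r_{ij}$ and $\bar s_{ij}$ be the parts of $\bar r_i$ and $\bar s_i$ of degree $j$. For $0\le j\le L$, put
\[
z_{ij}'=z_i+\phi(\bar r_{i1}+\dots+\bar r_{ij}+\bar s_{i,j+1}+\dots+\bar s_{iL})\le2z_i.
\]
Then $z_{i0}'=z_{iL}'$, so $j$ can be read modulo $L$. After a subdivision, $b_{ij}\ge g_{ij}+g_{ij}'$, where $g_{ij}$ has value $z_i$ and $g_{ij}'$ has value $z_{ij}'$. Adjoin generators $t_{ij}$ of degree $j$ and value $\phi(\bar r_{i,j+1})$, and call the resulting chart $F_1$. Let $F_0$ have generators $x_{ij},x_{ij}'$ of degree $j$, and put
\begin{align*}
\sigma(x_{ij})&=g_{ij}+t_{ij},&\tau(x_{ij})&=g_{i,j+1}+\bar r_{i,j+1},\\
\sigma(x_{ij}')&=g_{ij}'+t_{ij},&\tau(x_{ij}')&=g_{i,j+1}'+\bar s_{i,j+1}.
\end{align*}
In each line the two values agree. So $F_0$ is a chart via $\sigma$, and $\tau$ is a morphism once isomorphisms are chosen. The morphism $\sigma$ is good. Put
\[
g_i=\sum_j\sigma(x_{ij}),\quad c_i=d_i-\sum_jg_{ij},\quad g_i'=\sum_j\sigma(x_{ij}'),\quad c_i'=d_i-\sum_jg_{ij}'.
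\]
Then \eqref{e:two} holds with $\tau\sigma^{-1}$ in place of $\alpha$. The resulting isomorphism $\tilde f_i:\phi(r_i)\to\phi(s_i)$ is supported on the summand $\phi(\sum_jb_{ij})$ of $\phi(d_i)$. By (P1), $f_i$ and $\tilde f_i$ are supported on a common summand $\propto z_i$. By (P3), the automorphism $f_i\tilde f_i^{-1}$ is supported on $\phi(g_{i0}')$. We absorb it into the isomorphism chosen for $\tau$ at $x_{i,L-1}'$. Then $\tilde f_i=f_i$.

Lemma~\ref{l:amalg} now gives graded charts $F_n$ and morphisms $\sigma,\tau:F_n\to F_{n+1}$ with $\tau\sigma=\sigma\tau$. Let $G_+$ be the direct limit of the $F_{2n}$ along $\tau\sigma$, with the degrees in $F_{2n}$ lowered by $n$. The objects $\phi(g)$ are defined through the isomorphisms of the connecting morphisms. The morphisms $\tau^2$ induce an automorphism $\alpha$ of degree $1$, whose inverse is induced by $\sigma^2$. Map $F_1$ to $G_+$ through $\sigma:F_1\to F_2$. Then $\alpha\sigma=\tau$ on $F_0$, which finishes the proof.
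\end{proof}

\section{The range of ordered $K$-theory}

We keep $M$, $\fB$ and $\omega$, and now assume that $M$ is countable.

\subsection{Crossed products}

Let $(G,\alpha)$ be as in Proposition~\ref{p:auto}. By \cite{El1}, there are a stable AF algebra $\fD$ with $V(\fD)=G_+$ and an automorphism of $\fD$ inducing $\alpha$, again denoted by $\alpha$. They can be chosen so that $\alpha$ restricts to an automorphism of a dense increasing union $\fD_\infty=\bigcup\fD_k$ of finite-dimensional subalgebras. The grading is given by central projections $e_j$, $j\in\Z/L$, in the multiplier algebra, with $\alpha(e_j)=e_{j+1}$. We may assume $e_j\fD_k\subseteq\fD_k$ and $\alpha(\fD_k)\subseteq\fD_{k+1}$. Let $u$ be the canonical unitary multiplier of $\fD\rtimes\Z$. An element has \emph{width} $\rho$ if it has the form $\sum_{|n|\le\rho}d_nu^n$ with $d_n\in\fD_\infty$.

\begin{lemma}\label{l:labels}
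If $a,b\in V(\fD)$ have the same image in $V(\fD\rtimes\Z)$, then $\phi(a)=\phi(b)$ in $M^*$.
\end{lemma}

\begin{proof}
The classes $a$ and $b$ generate the same $\alpha$-invariant ideal $\fI$ of $\fD$, and they agree in $K_0(\fI\rtimes\Z)$. By the Pimsner--Voiculescu sequence, $a+g+\alpha(g')=b+\alpha(g)+g'$ for some $g,g'\in V(\fI)$. Since $\phi(g+g')\propto\phi(a)$ and $\phi(g+g')\propto\phi(b)$, separativity applies.
\end{proof}

Part (i) of the next lemma is a decomposition in the sense of Willett and Yu \cite{WY}. An and Liu \cite{AL} proved that such decompositions imply real rank zero. We argue directly, since we also need the classes of the projections. The link between cutting a band matrix and almost commuting matrices is due to Davidson \cite{Da}.

\begin{lemma}\label{l:cut}
Given $\rho$ and $\epsilon>0$, the following holds whenever $L=8\ell$ is large enough, independently of $G$. For every finite set $X$ of contractions of width $\rho$ there are finite-dimensional subalgebras $\fC_0,\fC_1$ and $\fE\subseteq\fC_0\cap\fC_1$ of $\fD\rtimes\Z$, and a positive contraction $h\in\fE$, such that
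\begin{itemize}
\item[(i)] $\|[h,x]\|<\epsilon$, $hx\in\fC_1$, $(1-h)x\in\fC_0$ and $h(1-h)x\in\fE$ for $x\in X$;
\item[(ii)] each self-adjoint $x\in X$ is within $\epsilon$ of a real linear combination of orthogonal projections whose classes come from $V(\fD)$.
\end{itemize}
\end{lemma}

\begin{proof}
For an interval $T$ of at most $L$ integers, let $\fD[T]$ be the span of the sets $u^je_0\fD_\infty u^{-k}$ with $j,k\in T$. It is isomorphic to $\mathsf M_{|T|}(e_0\fD_\infty)$. So it is locally finite-dimensional, and the classes of its projections come from $V(\fD)$. Both $\fD[-4\ell,4\ell-1]$ and $\fD[0,8\ell-1]$ contain $\fE_\infty=\fD[0,4\ell-1]\oplus\fD[4\ell,8\ell-1]$.

Assume $\ell\ge\rho$, and choose a projection $p\in\fD_\infty$ acting as a unit on $X$. Let $f:\Z/L\to[0,1]$ be $0$ on $[-\ell,\ell]$, be $1$ on $[3\ell,5\ell]$, and be linear in between. Put
\[
h=\sum_jf(j)e_jp,\qquad p_0=\sum_{f(j)=0}e_jp,\qquad p_1=\sum_{f(j)=1}e_jp.
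\]
Each $x\in X$ is a sum of terms $e_jd_nu^n$, which we view as steps from $j-n$ to $j$. Let $x_0$ collect the steps which cross between $-1$ and $0$, and $x_1$ those which cross between $4\ell-1$ and $4\ell$. Let $x_2$ be the rest. Then
\[
x_0=p_0x_0p_0\in\fD[-4\ell,4\ell-1],\qquad x_1=p_1x_1p_1\in\fD[0,8\ell-1],\qquad x_2\in\fE_\infty,
\]
and all three have norm at most $2\rho+1$. Also $\|[h,x]\|=\|[h,x_2]\|\le(2\rho+1)\rho/(2\ell)$. Let $\fE$ be generated by the $e_jp$ and all the $x_2$. For $i=0,1$, let $\fC_i$ be generated by $\fE$ and all the $x_i$. This gives (i).

Let $x$ be self-adjoint. Lin's theorem \cite{Lin2} says that almost commuting self-adjoint contractive matrices are close to commuting ones, uniformly in the size. So there are commuting self-adjoint $x',h'\in\fE$ within $\delta$ of $x_2$ and $h$, where $\delta$ depends only on $\rho$ and $\ell$, and tends to $0$ as $\ell\to\infty$. Let $q$ be the spectral projection of $h'$ for $(\frac12,\infty)$. Then $\|qp_0\|\le2\|h'p_0\|\le2\delta$, and likewise $\|(p-q)p_1\|\le2\delta$. Hence $x$ is within $\delta+8\delta(2\rho+1)$ of
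\[
q(x'+x_1)q+(p-q)(x'+x_0)(p-q).
\]
The two summands are orthogonal self-adjoint elements of $\fC_1$ and $\fC_0$. This gives (ii).
\end{proof}

\subsection{The inductive limit}

\begin{defin}
A \emph{block} is the universal $C^*$-algebra $\fU$ generated by a finite-dimensional algebra $\fC$ and finitely many $v_i$ with $v_i^*v_i=p_i$ and $v_iv_i^*=q_i$, where $p_i,q_i$ are given nonzero projections in $\fC$. A \emph{labelling} consists of
\begin{itemize}
\item a homomorphism $\phi:V(\fC)\to M$, nonzero on the generators, with $\phi[p_i]=\phi[q_i]$;
\item a homomorphism $\beta:\fU\to\fB$ which induces $\omega\phi$ on $V(\fC)$.
\end{itemize}
A \emph{morphism} of labelled blocks is a homomorphism $\gamma:\fU\to\fU'$ which maps $\fC$ into $\fC'$ preserving labels, and such that $\beta'\gamma$ and $\beta$ are joined by a homotopy which is constant on $\fC$.
\end{defin}

Morphisms need not be unital, and they can be composed. Part (c) below is proved by the stability argument of Herman and Ocneanu \cite{HO}.

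\begin{propo}\label{p:step}
Let $\fU$ be a labelled block, $X\subseteq\fU$ a finite set of contractions, and $\epsilon>0$. There is a morphism $\gamma:\fU\to\fU'$ with the following properties.
\begin{itemize}
\item[(a)] There are finite-dimensional $\fC_0,\fC_1,\fE\subseteq\fU'$ and a positive contraction $h\in\fE$ such that Lemma~\ref{l:cut}(i) holds up to $\epsilon$ for $\gamma(X)$, and the unit ball of $\fE$ is within $\epsilon$ of both $\fC_0$ and $\fC_1$.
\item[(b)] For self-adjoint $x\in X$, the element $\gamma(x)$ is within $\epsilon$ of a real linear combination of orthogonal projections whose classes come from $V(\fC')$.
\item[(c)] If $\beta_0,\beta_1:\fU'\to\fB$ are joined by a homotopy which is constant on $\fC'$, there is a unitary $z\in\widetilde\fB$ with $\|z\beta_0\gamma(x)z^*-\beta_1\gamma(x)\|<\epsilon$ for $x\in X$.
\end{itemize}
Moreover, elements of $V(\fC)$ with the same image in $V(\fU)$ have the same label.
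\end{propo}

\begin{proof}
We may assume that $X$ consists of $*$-polynomials in the generators, of degree at most $n$ in the $v_i$. The labelling makes $V(\fC)$ a chart, and the $\beta(v_i)$ define isomorphisms $f_i$. Apply Proposition~\ref{p:auto}, with $L=8\ell$ large in terms of $X$ and $\epsilon$, and form $\fD$.

Let $\fU_k$ be the universal $C^*$-algebra generated by $\fD_{k+1}$ and a partial isometry $u_k$ from $1_{\fD_k}$ to $\alpha(1_{\fD_k})$ which implements $\alpha$ on $\fD_k$. It is a block, with one partial isometry for each simple summand of $\fD_k$. The maps $u_k\mapsto u_{k+1}1_{\fD_k}$ give an inductive system with limit $\fD\rtimes\Z$. Indeed, in a nondegenerate representation of the limit, the $u_k$ converge strongly to a unitary implementing $\alpha$.

For large $m$, choose $\gamma:\fC\to\fD_m$ inducing $\theta$, such that \eqref{e:two} holds for projections in $\fD_m$. Fix a projection in $\fD_m$ of class $c_i+g_i$. There are partial isometries $w$ and $w'$ from it to $\gamma(p_i)$ and $\gamma(q_i)$, each of the form $w_1+w_2u_mq$. Here $w_1,w_2\in\fD_m$, and $q\in\fD_m$ is a projection of class $g_i$ or $g_i'$. Put $\gamma(v_i)=w'w^*$. This defines $\gamma:\fU\to\fU_k$ for $k\ge m$, and the image of $X$ in $\fD\rtimes\Z$ has width $2n$. The last claim of the proposition now follows from Lemma~\ref{l:labels}.

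We take $\fU'=\fU_k$ with $k$ large. Then (a) and (b) follow from Lemma~\ref{l:cut}, since finite-dimensional algebras are semiprojective and $V$ is continuous.

To label $\fU_k$, consider the objects $\phi(y)$ for the generators of $V(\fD_{k+1})$, the isomorphisms $\alpha$ for the generators of $V(\fD_k)$, and the isomorphisms of $\theta$. These are finitely many data in $\cP^*$. They satisfy finitely many conditions with parameters in $\cP$, including the formulas for $\theta f_i\theta^{-1}$. By \L o\'s's theorem, such data exist in $\cP$. The objects define $\phi'$. Since $\fB$ is stable, they also define a homomorphism $\beta':\fD_{k+1}\to\fB$. The isomorphisms of $\theta$ give a partial isometry intertwining $\beta'\gamma$ and $\beta$ on $\fC$. It extends to a unitary in $\widetilde\fB$, again by stability, and after conjugating we have $\beta'\gamma=\beta$ on $\fC$. Representatives of the isomorphisms $\alpha$ extend $\beta'$ to $\fU_k$. The formula for $\theta f_i\theta^{-1}$ says that $\beta'\gamma(v_i)$ is homotopic to $\beta(v_i)$. So $\gamma$ is a morphism.

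For (c), choose a finite-dimensional $\mathfrak F\subseteq e_0\fD_\infty$ containing $\alpha(e_{L-1}\fD_m)$ and $\alpha^{-j}(e_j\fD_m)$ for $0\le j<L$. Take $k$ so large that $\alpha^j(\mathfrak F)\subseteq\fD_k$ for $0\le j\le L$. Let $\beta_t$ be the homotopy, which we suppress on $\fD_{k+1}$. Put $U_t=\beta_t(u_k)$ and $Q_j=\alpha^j(1_{\mathfrak F})$. Then $W_t=U_0^{*L}U_t^LQ_0$ is a path of unitaries, starting at $Q_0$, in the commutant of $\mathfrak F$ in $Q_0\fB Q_0$. This commutant is a direct sum of corners of $\fB$. By Remark~\ref{r:facts}(3), it contains a unitary $c$ with $\|c-Q_0\|\le\pi/L$ and $\|c^L-W_1\|\le1/L$. With $c^0=Q_0$, put
\[
z=\sum_{j=0}^{L-1}U_1^jc^{-j}U_0^{*j}+1-\sum_{j=0}^{L-1}Q_j.
\]
This unitary commutes with $\fD_m$. For $j<L-1$, the element $zU_0z^*Q_j=U_1^{j+1}c^{-1}U_1^{*j}$ is within $\pi/L$ of $U_1Q_j$. For $q=e_{L-1}1_{\fD_m}$ we have $z\alpha(q)=\alpha(q)$. So $zU_0z^*q=U_0^Lc^{L-1}U_1^{*(L-1)}q$, which is within $5/L$ of $U_1q$. The errors in different degrees have orthogonal sources and ranges, so $\|(zU_0z^*-U_1)1_{\fD_m}\|\le5/L$. This gives (c) for large $L$.
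\end{proof}

\begin{propo}\label{p:limit}
Every labelled block $\fU_1$ is the first term of a sequence of morphisms $\fU_1\to\fU_2\to\cdots$ whose limit $\fA$ has the following properties.
\begin{itemize}
\item[(a)] $\fA$ has real rank zero and nuclear dimension at most one, and all its subquotients satisfy the UCT.
\item[(b)] The labels induce an isomorphism $V(\fA)\cong M$. We write $\fA(I)$ for the ideal corresponding to $I$.
\item[(c)] There is a homomorphism $\Phi:\fA\to\fB$ which on each $\fU_n$ induces the same maps on $V$ and $K_1$ as $\beta_n$. It maps $K_1(\fA(I))$ onto $K_1(\fB(I))$ for all $I$.
\end{itemize}
\end{propo}

\begin{proof}
We use two further kinds of morphisms. Given $0\ne x\in M$ and a class in $K_1(\fB(\gen x))$, we pass from $\fU$ to $\fU\oplus C(\mathbb T)$. The unit of the new summand has label $x$, and $\beta$ sends its generator to a unitary of the given class. Given two nonzero elements of $V(\fC)$ with the same label, we pass to $\mathsf M_N(\fU)$ and adjoin a partial isometry between projections representing them. In both cases $\beta$ extends because $\fB$ is stable.

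Only countably many such tasks arise at each stage, so we can arrange that all of them are eventually carried out. After each task we apply Proposition~\ref{p:step}, and we let $\gamma_n:\fU_n\to\fU_{n+1}$ be the composite. Here we use $\epsilon=2^{-n}$ and the image of a finite set $X_n\subseteq\fU_n$. For each $l\le n$, this set contains the images of the first $n$ terms of a fixed dense sequence in the unit ball of $\fU_l$, and their real parts.

By Proposition~\ref{p:step}(b), $\fA$ has real rank zero, and the class of every projection in $\fA$ comes from some $V(\fC_n)$. By refinement these classes generate $V(\fA)$. Elements of $\varinjlim V(\fC_n)$ with the same label agree in $V(\fA)$ by construction. The converse holds by the last claim of Proposition~\ref{p:step}. Every element of $M$ occurs as a label. This proves (b).

Proposition~\ref{p:step}(a) shows that the unitization of $\fA$ decomposes over finite-dimensional algebras in the sense of \cite[Definition~1.1]{WY}. This property passes to quotients. A separable unital algebra with it satisfies the UCT \cite[Theorem~1.2]{WY} and has nuclear dimension at most one \cite[Theorem~3.2]{JW}. Every subquotient is the kernel of a surjection between quotients, so (a) follows from the two-out-of-three property of the UCT.

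By Proposition~\ref{p:step}(c), there are unitaries $z_n$ such that $\operatorname{Ad}(z_n)\beta_{n+2}\gamma_{n+1}$ and $\beta_{n+1}$ agree on $\gamma_n(X_n)$ up to $2^{-n}$. So the maps $\operatorname{Ad}(z_1\cdots z_n)\beta_{n+2}$ converge pointwise on every $\fU_l$. Their limit defines $\Phi$. Surjectivity on $K_1$ is ensured by the tasks of the first kind.
\end{proof}

It remains to remove the kernel of $K_1(\Phi)$. For a block with partial isometries $v_1,\dots,v_k$, define $\partial:\Z^k\to K_0(\fC)$ by $\partial(n)=\sum n_i([q_i]-[p_i])$. For $n\in\ker\partial$, take the direct sum of $n_i$ copies of each $v_i$, using $v_i^*$ for negative $n_i$, and close it up to a unitary by a partial isometry over $\fC$. This defines a homomorphism $\lambda:\ker\partial\to K_1(\fU)$.

\begin{lemma}\label{l:lambda}
The map $\lambda$ is an isomorphism.
\end{lemma}

\begin{proof}
The block is Morita equivalent to the $C^*$-algebra of a separated graph. It has one vertex for each summand of $\fC$, and one vertex for each $i$, at which two sets of edges record the ranks of $p_i$ and $q_i$. So $K_1(\fU)\cong\ker\partial$ as abstract groups, by \cite[Theorem~5.2]{AG1}. It therefore suffices to show that $\lambda$ is split injective. Represent $\fC$ with infinite multiplicities, and send the $v_i$ to Fredholm partial isometries of arbitrary indices. This gives homomorphisms from $\fU$ to the Calkin algebra, and hence a map $K_1(\fU)\to\Z^k$ sending $\lambda(n)$ to $n$. Since $\ker\partial$ is a direct summand of $\Z^k$, we are done.
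\end{proof}

\begin{lemma}\label{l:kill}
Suppose that every quotient of $\fB$ has torsion-free $K_1$. If $\fU$ is a labelled block and $\beta_*\lambda(n)=0$, then $\gamma_*\lambda(n)=0$ for some morphism $\gamma:\fU\to\fU'$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:limit} with $\fU_1=\fU$. Let $H(J,I)$ be the kernel of $\Phi_*$ on $K_1(\fA(J)/\fA(I))$, and put $H(J)=H(J,0)$ and $H=H(M)$. On ideals, $\Phi_*$ is bijective on $K_0$ and surjective on $K_1$. A chase in the six-term sequences therefore gives $H(J,I)=H(J)/H(I)$. Applying this to $\fA(I+J)/\fA(I)\cong\fA(J)/\fA(I\cap J)$, we see that $I\mapsto H(I)$ preserves finite sums and intersections. The quotient $\fA/\fA(I)$ is the limit of the blocks obtained by deleting the summands with labels in $I$. By Lemma~\ref{l:lambda} its $K_1$-group is torsion-free, and hence so is $H/H(I)$.

Let $I_i=\gen{\phi[p_i]}$ and $S=\sum n_iH(I_i)$. For an ideal $P$, let $n_P$ be the greatest common divisor of the $n_i$ with $I_i\not\subseteq P$. Let $\kappa\in H$ be the image of $\lambda(n)$. Then
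\begin{equation}\label{e:local}
\kappa\in n_PH+H(P)\quad\text{for all $P$}.
\end{equation}
Indeed, in the quotient block the image of $n$ is divisible by $n_P$. If $n_P\ne0$, the class $\lambda(n/n_P)$ of that block maps to a torsion element of $K_1(\fB/\fB(P))$, and so to zero. Every element of $S$ also satisfies \eqref{e:local}.

We claim that $\kappa\in S$. In the finite distributive lattice generated by $0$, $M$ and the $I_i$, choose $J$ minimal with $\kappa\in S+H(J)$. For the proof of the claim we may assume $\kappa\in H(J)$. Suppose $J\ne0$, and let $J'$ be maximal below $J$ in the lattice. By distributivity, the lattice contains $P$ and $Q$ with $P\cap J=J'$ and $Q+J'=J$, such that each of its members lies in $P$ or contains $Q$. Write $\kappa=n_P\kappa'+\kappa''$ as in \eqref{e:local}, with $\kappa'=0$ if $n_P=0$. By torsion-freeness, $\kappa'\in H(J+P)=H(Q)+H(P)$, so we may take $\kappa'\in H(Q)$. Then $n_P\kappa'\in S$ and $\kappa''\in H(P)\cap H(J)=H(J')$. This contradicts minimality.

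Thus $\kappa=-\sum n_i[w_i]$ for unitaries $w_i\in p_i\fA p_i$ with classes in $H$. We may assume that they come from unitaries in $p_i\fU_lp_i$ for some $l$. Each $\beta_l(w_i)$ is null-homotopic by Remark~\ref{r:facts}. So replacing the image of $v_i$ by $v_iw_i$ gives another morphism $\fU\to\fU_l$. It sends $\lambda(n)$ to a class which vanishes in $K_1(\fA)$, and hence at some later stage.
\end{proof}

\subsection{The main theorems}

We now drop the standing assumptions.

\begin{theor}\label{t:range}
For a countable monoid $M$, the following are equivalent.
\begin{itemize}
\item[(1)] $M\cong V(\fA)$ for a $C^*$-algebra $\fA$ with real rank zero and finite nuclear dimension.
\item[(2)] $M$ is almost unperforated, and $M\cong V(\fA)$ for a $C^*$-algebra $\fA$ with real rank zero.
\item[(3)] $M$ is an almost unperforated conical refinement monoid with the halving property.
\item[(4)] $M$ is an almost unperforated separative conical refinement monoid, and $K_0(I)\to K_0(J)$ is injective whenever $J/I$ is of abelian type.
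\item[(5)] $M\cong V(\fA)$ for a separable $C^*$-algebra $\fA$ with real rank zero and nuclear dimension at most one, all of whose subquotients satisfy the UCT.
\end{itemize}
\end{theor}

\begin{proof}
Lemma~\ref{l:dimnuc} and Corollary~\ref{c:au} show that (1) implies (2). By Theorem~\ref{t:halving}, (2) implies (3). Conditions (3) and (4) are equivalent by Lemma~\ref{l:sep} and Proposition~\ref{p:index}. Proposition~\ref{p:limit}, with $\fB=0$ and $\fU_1=0$, shows that (3) implies (5). Clearly (5) implies (1).
\end{proof}

Passing to $\fA\otimes\K$ or to a full corner of it, the algebra in (5) can be taken stable, or unital with any prescribed order unit as the class of its identity.

\begin{theor}\label{t:kone}
Let $M$ satisfy the conditions of Theorem~\ref{t:range}. Let $\fB$ be a separable stable $C^*$-algebra with real rank zero and stable weak cancellation, and let $\omega:M\to V(\fB)$ be an ordering. The following are equivalent.
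\begin{itemize}
\item[(1)] $K_1(\fB(J)/\fB(I))=0$ whenever $J/I$ is of abelian type.
\item[(2)] There are an algebra $\fA$ as in Theorem~\ref{t:range}(5) and an embedding $\Phi:\fA\to\fB$ which induces $\omega$ and is surjective on $K_1$ of every subquotient.
\end{itemize}
If these conditions hold and every quotient of $\fB$ has torsion-free $K_1$, then $\fA$ and $\Phi$ can be chosen so that
\[
\Phi_*:K_*(\fA(J)/\fA(I))\to K_*(\fB(J)/\fB(I))
\]
is an isomorphism for all ideals $I\subseteq J$ of $M$.
\end{theor}

\begin{proof}
Assume (2), and let $J/I$ be of abelian type. Then $\fA(J)/\fA(I)$ is Morita equivalent to a unital algebra with real rank zero which has no two orthogonal equivalent nonzero projections. If $px(1-p)\ne0$ for a projection $p$ in this algebra, real rank zero would produce such a pair. So all its projections are central. It is therefore a commutative AF algebra, and its $K_1$-group vanishes. This gives (1).

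Assume (1), and apply Proposition~\ref{p:limit}. The kernel of $\Phi$ contains no nonzero projection, so $\Phi$ is injective. On ideals, $\Phi_*$ is bijective on $K_0$ and surjective on $K_1$, and (2) follows from the six-term sequences.

In the torsion-free case, we add to the tasks in the proof of Proposition~\ref{p:limit} an application of Lemma~\ref{l:kill} for each element of the kernel of each $K_1(\beta_n)$. Then $\Phi_*$ is injective on $K_1(\fA)$, and so on its subgroups $K_1(\fA(I))$. The five lemma finishes the proof.
\end{proof}

\section{Applications}

\subsection{The realization problem}

A refinement monoid is \emph{tame} if it is a direct limit of finitely generated refinement monoids. Tame monoids are unperforated and separative \cite{AG2}. So Theorem~\ref{t:range} gives the following answer to the question from \cite{ABCPV} mentioned in the introduction.

\begin{corol}
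A countable tame conical refinement monoid is $V(\fA)$ for a $C^*$-algebra $\fA$ with real rank zero if and only if $K_0(I)\to K_0(J)$ is injective whenever $J/I$ is of abelian type.
\end{corol}

\begin{examp}
The condition is not automatic. The Toeplitz monoid $M=\langle x,y\mid x+y=x\rangle$ is a finitely generated conical refinement monoid. For $I=\gen y$, both $I$ and $M/I$ are isomorphic to $\Z_+$, and the map $K_0(I)\to K_0(M)$ is zero. Here the obstruction reduces to the classical fact that an extension of AF algebras is AF.
\end{examp}

\begin{corol}
Let $M$ be a countable conical refinement monoid. If $2x\le x$ for all $x\in M$, or if $M$ is cancellative and almost unperforated, then $M\cong V(\fA)$ with $\fA$ as in Theorem~\ref{t:range}(5).
\end{corol}

\begin{proof}
In the first case $ky\le y$ gives almost unperforation, and halving holds with $z=x$. In the second case halving holds with $z=0$.
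\end{proof}

\subsection{Comparison and weak cancellation}

Lemma~\ref{l:sep} and Corollary~\ref{c:au} do not use countability. Together with Theorem~\ref{t:halving} and Lemma~\ref{l:dimnuc}, they give the following.

\begin{corol}\label{c:weak}
Let $\fA$ have real rank zero. If $\fA$ has finite nuclear dimension, then $V(\fA)$ is almost unperforated. If $V(\fA)$ is almost unperforated, then $\fA$ has stable weak cancellation.
\end{corol}

In particular, stable weak cancellation may be omitted from the hypotheses of the fullness criterion in \cite{ERR} for algebras of finite nuclear dimension.

\subsection{Subalgebras and extensions}

\begin{corol}
Let $\fB$ be a separable stable $C^*$-algebra with real rank zero such that $V(\fB)$ is almost unperforated. Then $\fB$ contains a subalgebra $\fA$ as in Theorem~\ref{t:range}(5) such that the inclusion induces an isomorphism $V(\fA)\cong V(\fB)$. If every quotient of $\fB$ has torsion-free $K_1$, then $\fA$ can be chosen so that the inclusion induces isomorphisms on the ordered $K$-theory of all subquotients.
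\end{corol}

\begin{proof}
By Corollary~\ref{c:weak}, the identity of $V(\fB)$ is an ordering. It is unobstructed by the first paragraph of the proof of Theorem~\ref{t:kone}, applied to $\fB$ itself.
\end{proof}

If $\fB$ is purely infinite with real rank zero, then an element of $V(\fB)$ is the same as an ideal generated by a projection together with a class in its $K_0$-group. An ordering is then just a compatible identification of ideals and $K_0$-groups. We spell this out in the setting of \cite{ERR}, where it covers both full and non-full extensions.

\begin{corol}
Let $M$ satisfy the conditions of Theorem~\ref{t:range} and have exactly one nontrivial ideal $I$. Let
\[
0\to H'\to H\to H''\to K_0(I)\to K_0(M)\to K_0(M/I)\to0
\]
be an exact sequence extending the canonical maps, with $H'$ and $H''$ countable and torsion-free. It is the six-term sequence of a $C^*$-algebra $\fA$ with real rank zero and $V(\fA)\cong M$ if and only if $H'=0$ when $I\cong\Z_+$, and $H''=0$ when $M/I\cong\Z_+$. In that case $\fA$ can be chosen as in Theorem~\ref{t:range}(5).
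\end{corol}

\begin{proof}
An algebra with real rank zero and monoid $\Z_+$ is elementary, so the conditions are necessary. By \cite[Proposition~5.4]{Ro2}, the sequence is realized by an essential extension $\fB$ of stable Kirchberg algebras, which we may take to be stable. It is purely infinite, and it has real rank zero since its exponential map vanishes. Thus $V(\fB)=\{0\}\sqcup K_0(I)\sqcup K_0(M)$, and the natural map $M\to V(\fB)$ is an ordering. A simple subquotient of abelian type is isomorphic to $\Z_+$, and if $M$ is of abelian type, then so are $I$ and $M/I$. So the ordering is unobstructed, and Theorem~\ref{t:kone} applies.
\end{proof}

\end{document}
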